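\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}

\title{Existence and farfield asymptotics of dislocations\\ in the isotropic Swift--Hohenberg equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

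\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove that the isotropic Swift--Hohenberg equation in the plane has, for every parameter value just above onset, a stationary isolated dislocation with Burgers number one. The solution minimizes the energy under compactly supported perturbations, and its wavenumber at infinity is zigzag-critical. Its phase converges uniformly to the nonlinear self-similar profile predicted by Meiron and Newell and by Brener and Marchenko. Such asymptotics hold for every minimizing defect of finite energy. The proof makes the energy density nonnegative by adding null Lagrangians and compares it sharply with the energy of a smectic. Compactness then follows from the attraction between dislocations of opposite sign.
\end{abstract}

\section{Introduction}

Stripes in convection cells, on sand beds, or in layered liquid crystals are rarely perfect. Their most common flaw is the dislocation: one stripe ends, and its neighbors bend to close the gap. Dislocations allow a pattern to change its wavenumber, and they govern much of its slow evolution \cite{CH}. The standard model in which they are studied is the Swift--Hohenberg equation
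\begin{equation}\label{e:sh}
u_t=-(\Delta+1)^2u+\mu u-u^3,\qquad z=(x,y)\in\R^2.
\end{equation}

Most existence proofs for defects treat one spatial variable as time. This yields grain boundaries \cite{HS1,SW14} and radially symmetric patterns \cite{Sc}. For dislocations, the closest result is due to Haragus and Scheel \cite{HS2}, who add an anisotropic term to \eqref{e:sh} and find traveling and standing dislocations in an infinite strip. Scheel and Wu \cite{SW} work in the whole space. They show that a weak localized inhomogeneity pins diffusively stable stripes and deforms them by a dipole field, which is determined by the linearized equation. They ask whether the linearization determines the farfield more generally, and point to zigzag-critical stripes as a test case. To our knowledge, it has remained open whether \eqref{e:sh} itself has an isolated dislocation.

Formal theory shows why this is not a perturbation problem. A dislocation climbs along the stripes unless their wavenumber minimizes the energy \cite{SZ,PZM}, and that wavenumber lies exactly on the zigzag boundary. There the phase diffusivity along the stripes vanishes. The phase then obeys the elasticity of a smectic, whose nonlinearity does not become negligible at large distances. Meiron and Newell \cite{MN} described the stationary dislocation by a self-similar solution of the phase equation. Its explicit form appears in \cite{BM,EINP}, and Santangelo and Kamien \cite{SK} derived it by completing a square in the smectic energy. The same identity gives rigorous lower bounds for that energy \cite{NY}. These works start from a phase model, which breaks down in the core of the defect.

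We construct the dislocation as an exact solution of \eqref{e:sh} and prove the predicted farfield. The method is variational. It works at fixed $\mu$ and uses no amplitude equation, no approximate core, and no symmetry constraint.

\paragraph{Setup and main results.}
Equation \eqref{e:sh} is the gradient flow of the energy with density
\[
\cF(u)=\tfrac12(\Delta u)^2-|\nabla u|^2+P(u),\qquad P(u)=\tfrac{1-\mu}2u^2+\tfrac14u^4 .
\]
Let $\langle\cdot\rangle$ denote the mean of a periodic function. For small $\mu>0$ there is an even periodic equilibrium $U(x)=\sqrt{4\mu/3}\,\cos kx+O(\mu^{3/2})$ whose wavenumber $k$ is fixed by the zigzag condition $\langle U''^2\rangle=\langle U'^2\rangle$; see Lemma \ref{l:U}. We write $\ell=2\pi/k$ for its period. A \emph{stripe} is a function $U(n\cdot z+\tau)$ with $|n|=1$ and $\tau\in\R$. Let $d_u(z)$ be the distance in $L^2(B_1(z))$ from $u$ to the set of stripes.

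\begin{definition}
A \emph{minimizing defect} is a stationary solution $u$ of \eqref{e:sh}, bounded with all derivatives, such that $d_u\in L^2(\R^2)$ and
\begin{equation}\label{e:min}
\int_{\R^2}\big(\cF(u+f)-\cF(u)\big)\ge0\qquad\text{for all }f\in C_0^\infty(\R^2).
\end{equation}
\end{definition}

The farfield involves a length $\lambda=\lambda(\mu)>0$. Its square is the ratio of the bending and compression moduli of $U$, defined in Lemma \ref{l:cell}. With $\mathcal N$ the standard normal distribution function and $b\in\Z$, put
\begin{equation}\label{e:Psib}
\Psi_b(x,y)=-2\lambda\sgn(x)\log\Big(1+\big(e^{-b\ell/4\lambda}-1\big)\,\mathcal N\Big(\frac{y}{\sqrt{2\lambda|x|}}\Big)\Big).
\end{equation}
This function jumps by $b\ell$ across the positive $y$-axis. As a map from $\R^2\setminus\{0\}$ to $\R/\ell\Z$, it is smooth and has degree $b$.

\begin{theorem}[Existence of dislocations]\label{t:1}
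There is $\mu_0>0$ such that for every $0<\mu<\mu_0$, equation \eqref{e:sh} has a minimizing defect $u$ with
\[
u(x,y)-U\big(x+\Psi_1(x,y)\big)\longrightarrow0\qquad\text{as }|(x,y)|\to\infty,
\]
together with all derivatives.
\end{theorem}

\begin{theorem}[Farfield of minimizing defects]\label{t:2}
Let $0<\mu<\mu_0$ and let $u$ be any minimizing defect. After a rigid motion, there is $b\in\Z$ such that $u-U(x+\Psi_b)\to0$ as $|z|\to\infty$, together with all derivatives.
\end{theorem}

In Theorem \ref{t:1}, a horizontal line far below the core crosses exactly one more period of the pattern than a line far above it. The local wave vector tends to $(k,0)$ in every direction. By \eqref{e:min}, the linearization $-(\Delta+1)^2+\mu-3u^2$ is nonpositive on $L^2(\R^2)$, so the dislocation is spectrally stable.

\begin{remark}[The farfield is nonlinear]
Linear theory gives the expansion of \eqref{e:Psib} to first order in $b\ell/4\lambda$. Since $\ell/4\lambda\to\pi$ as $\mu\to0$ (Remark \ref{r:lambda}), it is wrong at leading order even at onset.
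\end{remark}

\paragraph{Outline.}
Section \ref{s:2} treats the smectic energy. In Section \ref{s:3} we replace $\cF$ by a nonnegative density and attach a phase and a Burgers number to solutions of finite energy. Section \ref{s:4} compares the two energies and determines the farfield of minimizing defects, up to one parameter. Section \ref{s:5} fixes that parameter and shows that the minimal energy with Burgers number one is attained. Section \ref{s:6} is a discussion.

\section{The smectic energy and the Hopf--Cole transform}\label{s:2}

In this section $\lambda,\ell>0$ are arbitrary. A \emph{box} is a set $Q=Q(L,W)=(-L,L)\times(-W,W)$, and $tQ=Q(tL,tW)$. Fix an even cutoff $\chi\in C_0^\infty((-2,2);[0,1])$ equal to $1$ on $[-1,1]$, and put $\chi_R(z)=\chi(x/R^2)\chi(y/R)$. Unmarked norms are $L^2$-norms in $y$.

A \emph{phase} is a continuous function $\psi$ with values in $\R/\ell\Z$. Outside a box it has a real branch in each half-plane $\pm x\ge0$. We let these branches agree on the negative $y$-axis, and bounds on $|\psi|$ refer to them. Define
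\[
v=\psi_y,\qquad \sigma=\psi_x+\tfrac12v^2,\qquad \kappa=v_y,\qquad g=\sigma-\lambda\sgn(x)\kappa,\qquad \cS=\sigma^2+\lambda^2\kappa^2,
\]
\[
S(\psi;\Omega)=\int_\Omega\cS,\qquad \cD(\psi;\Omega)=\int_\Omega g^2+2\lambda\int_{\Omega\cap\{x=0\}}v^2\,dy .
\]
For another phase $\tilde\psi$ we write $\tilde\sigma$ or $\sigma[\tilde\psi]$, and so on. The symmetry $\psi\mapsto-\psi(-x,y)$ exchanges the half-planes, so we often treat only $x>0$. The scaling $\psi\mapsto\psi(x/L,y/\sqrt L)$ multiplies $S$ and $\cD$ by $L^{-1/2}$.

\subsection{Energy identities}

Since $v_x=\sigma_y-v\kappa$, we have the identity of \cite{SK},
\begin{equation}\label{e:bps}
\cS=g^2+2\lambda\sgn(x)\,\sigma\kappa,\qquad \sigma\kappa=\partial_y\big(v\sigma-\tfrac13v^3\big)-\partial_x\big(\tfrac12v^2\big).
\end{equation}
We also use the interpolation inequalities
\begin{equation}\label{e:gn}
\int v^6\,dy\le4\|v\|^4\|v_y\|^2,\qquad \int\varphi_y^4\,dy\le C\|\varphi\|_\infty^2\|\varphi_{yy}\|^2 .
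\end{equation}
The first holds on lines and half-lines. The second holds on lines, and on bounded intervals after adding $C\|\varphi\|_\infty^4$.

A phase outside a box is \emph{admissible} if $\sigma,\kappa\in L^2$ and $\sup_x\|v(x,\cdot)\|<\infty$. By the equation for $v_x$, the function $v$ then has $L^2$ traces on vertical lines, and \eqref{e:bps} holds in distributions.

\begin{lemma}\label{l:id}
Let $\psi$ and $\tilde\psi=\psi+\varphi$ be admissible, where $\varphi$ is real-valued and vanishes on a larger box $Q$. Suppose $\|v(x,\cdot)\|\to0$ as $|x|\to\infty$. Then, on $Q^c$,
\begin{enumerate}
\item[(i)] $S(\tilde\psi)-S(\psi)\le\cD(\tilde\psi)-\cD(\psi)$;
\item[(ii)] if $\varphi$ is bounded, then $\cD(\psi+\chi_R\varphi)\to\cD(\tilde\psi)$ as $R\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), integrate the difference of the identities \eqref{e:bps} over $0<\pm x<X$. The vertical fluxes are integrable on these strips by \eqref{e:gn}. The terms at $|x|=X$ are $\lambda(\|v\|^2-\|\tilde v\|^2)\le o(1)$ as $X\to\infty$. For (ii), any cutoff $\zeta$ satisfies
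\begin{equation}\label{e:cut}
\begin{aligned}
g[\psi+\zeta\varphi]={}&(1-\zeta)g+\zeta\tilde g+\zeta_x\varphi+\zeta_y\varphi(v+\zeta\varphi_y)+\tfrac12\zeta_y^2\varphi^2-\tfrac12\zeta(1-\zeta)\varphi_y^2\\
&-\lambda\sgn(x)(2\zeta_y\varphi_y+\zeta_{yy}\varphi).
\end{aligned}
\end{equation}
For $\zeta=\chi_R$ we have $\iint(\zeta_x^2+\zeta_y^4+\zeta_{yy}^2)\le C/R$ and $\iint\zeta_y^2v^2\le CR^{-2}\int_{|x|<2R^2}\|v\|^2dx\to0$. Also $\varphi_y\in L^4(\R^2)$ by \eqref{e:gn}. Hence $g[\psi+\chi_R\varphi]\to\tilde g$ in $L^2$. The line integrals converge because $\|\zeta_y\varphi\|^2\le C/R$.
\end{proof}

\begin{lemma}\label{l:cacc}
Let $\psi$ be smooth and admissible outside $Q=Q(L,W)$, with bounded gradient. Suppose $|\psi|\le2h$ on $2Q\setminus Q$, where $h\ge6\lambda$. Then, with $C_\lambda$ depending only on $\lambda$,
\[
S(\psi;(2Q)^c)\le C_\lambda\big(\cD(\psi;Q^c)+hW/L+h^3L/W^3\big).
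\]
\end{lemma}

\begin{proof}
Let $\zeta=1-\chi(x/L)\chi(y/W)$ and $f=2-\tanh$. Multiply \eqref{e:bps} by $\zeta^4f(\psi/h)$ and integrate by parts over $x>0$. The term at $x=\infty$ is nonpositive. The terms containing $f'<0$ add up to
\[
\frac{2\lambda}h\zeta^4f'\Big(\frac{v^4}{12}-\frac{v^2\sigma}2\Big)\le-\frac{\lambda}{12h}\zeta^4|f'|v^4+\frac12\zeta^4\sigma^2 ,
\]
where we used $(v^2-6\sigma)^2\ge0$. Therefore
\[
\int_{x>0}\zeta^4\big(\cS+|f'|v^4/h\big)\le C\cD(\psi;Q^c)+C\int_{x>0}\zeta^3\big(|\zeta_x|v^2+|\zeta_y||v\sigma|+|\zeta_y||v|^3\big).
\]
On the support of $\nabla\zeta$ we have $|f'|\ge\cosh^{-2}2$. By Young's inequality, the last term is at most half the left side plus $C\int(h\zeta_x^2+h^3\zeta_y^4)$.
\end{proof}

\subsection{Truncation of the farfield}

We can prescribe $g\in L^2\cap L^\infty$ for $x>x_0\ge0$, together with $\psi(x_0,\cdot)$, and solve for $\psi$. Indeed, $v$ solves the forced Burgers equation $v_x+vv_y=\lambda v_{yy}+g_y$, with the energy estimate
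\begin{equation}\label{e:burg}
\|v(x)\|^2+\lambda\int_{x_0}^x\|\kappa\|^2\le\|v(x_0)\|^2+\lambda^{-1}\int_{x_0}^x\|g\|^2 .
\end{equation}
The Hopf--Cole transform $Z=e^{-\psi/2\lambda}$ solves $Z_x=\lambda Z_{yy}-gZ/2\lambda$, and it grows at most exponentially in all cases below. Let $X_t$ be Brownian motion with variance $2\lambda t$, and let $z_t=(x-t,y+X_t)$. The Feynman--Kac formula reads
\begin{equation}\label{e:fk}
Z(z)=\mathbb E\Big[Z(z_\tau)\exp\Big(-\frac1{2\lambda}\int_0^\tau g(z_t)\,dt\Big)\Big],
\end{equation}
where $\tau$ is the exit time from a region in $\{x>0\}$. By Jensen's inequality,
\begin{equation}\label{e:fk2}
|\psi(z)|\le2\lambda\log\mathbb E\exp\frac1{2\lambda}\Big(|\psi(z_\tau)|+\int_0^\tau|g(z_t)|\,dt\Big).
\end{equation}

\begin{lemma}\label{l:kh}
Let $f\in L^2((0,L)\times\R)$ and $a=\sqrt L\iint f^2$. Then
\[
\log\mathbb E\exp\int_0^L|f(t,X_t)|\,dt\le C_\lambda(a^{1/2}+a^{2/3}).
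\]
\end{lemma}

\begin{proof}
Cut $(0,L)$ into at most $2n$ intervals, each of length at most $L/n$ and carrying at most the fraction $1/n$ of $\iint f^2$. The heat kernel has norm $Ct^{1/4}$ in $L^2((0,t)\times\R)$. So, from any starting point and time in one of the intervals, the expected integral of $|f|$ over the rest of it is at most $\theta=Ca^{1/2}n^{-3/4}$. Khasminskii's lemma \cite[Lemma B.1.2]{Si} states that the exponential moment is then at most $(1-\theta)^{-1}$. Take the least $n$ with $\theta\le\frac12$. The Markov property gives the bound $4n\theta$.
\end{proof}

The next lemma removes $\cD$ outside a box and leaves the phase unchanged near the center.

\begin{lemma}\label{l:trunc}
There are $c,C>0$, depending only on $\lambda$, with the following property. Let $Q=Q(L,W)$ with $1\le W\le L$. Let $\psi$ be smooth and admissible outside $\frac13Q$, with bounded first and second derivatives. Suppose that $|\psi|\le2h$ on $Q\setminus\frac13Q$ with $h\ge1$, that $S(\psi;(\frac13Q)^c)\le T\le1$, and that
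\[
\omega:=L^2\exp\big(Ch+C(T\sqrt L)^{2/3}-cW^2/L\big)\le1 .
\]
Then for every sufficiently large square $Q^*=Q(W^*,W^*)$ there is an admissible $\tilde\psi=\psi+\varphi$, with $\varphi$ bounded and zero on $\frac12Q$, such that $\sup_x\|\tilde v\|\le C(1+\sup_x\|v\|)$ and
\[
\cD(\tilde\psi;(\tfrac12Q)^c)\le\cD(\psi;(\tfrac12Q)^c)-\cD(\psi;Q^*\setminus Q)+3\omega .
\]
\end{lemma}

\begin{proof}
Let $I=(W/2,W)$ and $I^*=I\cup(W^*,\infty)$. Define $\hat\psi$ on $(0,L)\times\R$ by
\[
\hat g=g\,1_{I^*}(y),\qquad \hat v(0,\cdot)=v(0,\cdot)1_{I^*},\qquad \hat\psi(0,W)=\psi(0,W).
\]
Then $|\hat\psi(0,y)|\le2h+\|v\|_\infty(y-W^*)_+$. Put $h'=h+(T\sqrt L)^{2/3}$. For large $W^*$, formula \eqref{e:fk2}, the Cauchy--Schwarz inequality and Lemma \ref{l:kh} give $|\hat\psi|\le Ch'$ on $(0,L)\times I$. On this rectangle, $Y=\hat Z-Z$ solves $Y_x=\lambda Y_{yy}-gY/2\lambda$, vanishes at $x=0$, and satisfies $|Y|\le e^{Ch'}$.

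We use an exponential weight, as in \cite{Da}. Let $\zeta=e^{\nu\dist(y,\partial I)}-1$, so that $\zeta'^2\le2\nu^2(\zeta^2+1)$. Testing with $\zeta^2Y$ and using $\int|g|f^2\le C\|g\|\|f\|^{3/2}\|f_y\|^{1/2}$, we obtain
\[
\frac d{dx}\|\zeta Y\|^2+\lambda\|(\zeta Y)_y\|^2\le\big(4\lambda\nu^2+C\|g\|^{4/3}\big)\|\zeta Y\|^2+4\lambda\nu^2We^{2Ch'} .
\]
Here $\int_0^L\|g\|^{4/3}dx\le C(T\sqrt L)^{2/3}$. Take $\nu=W/(32\lambda L)$. The assumption $\omega\le1$ makes $W^2/L$ large, so $\zeta\ge\frac12e^{\nu W/8}$ on $I'=(\frac58W,\frac78W)$. Gronwall's inequality gives
\begin{equation}\label{e:leak}
\sup_x\int_{I'}Y^2+\int_0^L\!\!\int_{I'}(Y^2+Y_y^2)\le L^3\exp\Big(Ch'-\frac{W^2}{256\lambda L}\Big).
\end{equation}

Let $\theta(y)$ increase smoothly from $0$ to $1$ across $I'$, and put $\tilde Z=Z+\theta Y$ for $0<x<L$, $y>0$. Over $I'$ we have $\tilde Z\ge e^{-Ch'}$ and
\[
\tilde g=g+2\lambda^2(2\theta'Y_y+\theta''Y)/\tilde Z .
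\]
By \eqref{e:leak}, the last term has $L^2$-norm at most $\omega/8$ for suitable $c,C$. Moreover, $\tilde v$ is a convex combination of $v$ and $\hat v$, plus $-2\lambda\theta'Y/\tilde Z$.

Proceed in the same way for $y<0$. Continue $\tilde\psi$ to $x>L$ by solving $\tilde g=g1_{(Q^*)^c}$. Repeat the construction for $x<0$; the two traces of $\varphi$ on $x=0$ agree. Both $\tilde g$ and $\tilde v(0,\cdot)$ now vanish on $Q^*\setminus Q$. Elsewhere they are unchanged, apart from the four error terms just estimated. This gives the bound on $\cD$. Admissibility and the bound on $\tilde v$ follow from \eqref{e:burg} and \eqref{e:leak}.

Finally, apply \eqref{e:fk} to $Z$ and $\tilde Z$, first in $\{0<x<L,\ |y|>W\}$ and then in $\{x>L\}$. Their boundary values are comparable, and $\tilde g-g$ is bounded and vanishes for $x>W^*$. Hence $\varphi$ is bounded.
\end{proof}

\subsection{Self-similar profiles and their interaction}

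For real $\beta_\pm$ with $\beta_+-\beta_-=b\ell$ and $b\in\Z$, we call
\begin{equation}\label{e:prof}
\Psi(x,y)=\mp2\lambda\log\Big(1+\big(e^{\mp\beta_\pm/2\lambda}-1\big)\mathcal N\big(y/\sqrt{2\lambda|x|}\big)\Big),\qquad\pm x>0,
\end{equation}
a \emph{profile}. It is a smooth phase of degree $b$ on $\R^2\setminus\{0\}$ with $g[\Psi]=0$. Its slope $V=\Psi_y$ solves $V_x+VV_y=\pm\lambda V_{yy}$, with $V(0\pm,\cdot)=\beta_\pm\delta_0$. The profile equals $\Psi_b$ when $\beta_++\beta_-=0$.

Take one profile, or two profiles centered at points $z_i=(x_i,y_i)$ with $x_1\ne x_2$. For $\varphi\in C_0^\infty(\R^2)$ put
\begin{equation}\label{e:I}
\Theta=\sum_i\Psi^i(\cdot-z_i)+\varphi,\qquad \cI(\Theta)=\int_\R\Big(\int_\R\Big(\cS[\Theta]-\sum_i\cS[\Psi^i(\cdot-z_i)]\Big)dy\Big)dx .
\end{equation}
To see that $\cI$ is finite, move $z_i$ to the origin and write $\Theta=\Psi+f$, with $f$ smooth near the line $x=0$. Then
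\begin{equation}\label{e:cross}
\cS[\Theta]-\cS[\Psi]=\pm2\lambda V_y(Vf_y+\sigma[f])+2\lambda^2V_yf_{yy}+(Vf_y+\sigma[f])^2+\lambda^2f_{yy}^2 .
\end{equation}
We have $\int(V^2+|V_y|)dy\le C|x|^{-1/2}$ and $2\int V_yVf_y\,dy=-\int V^2f_{yy}\,dy$. So the inner integral in \eqref{e:I} is $O(|x|^{-1/2})$ near $x=0$. At infinity it is $O(|x|^{-3/2})$.

\begin{lemma}[Torque and attraction]\label{l:int}
One can choose $z_i$ and $\varphi$ with $\cI(\Theta)<0$ in each of the following cases:
\begin{enumerate}
\item[(i)] there is one profile, and $\beta_++\beta_-\ne0$;
\item[(ii)] there are two profiles $\Psi_{b_1},\Psi_{b_2}$, and $b_1>0>b_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By \eqref{e:cross} and the equation for $V$, the part of the inner integral that is linear in $\varphi$ equals $\mp2\lambda\frac d{dx}\int V\varphi_y\,dy$. Hence $\cI(\Psi+t\varphi)=2\lambda t(\beta_++\beta_-)\varphi_y(0)+O(t^2)$.

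(ii) Let $z_1=0$ and $z_2=(1,Y)$, and let $\varphi$ be supported in $\{x<0\}\cup\{x>1\}$. For $0<x<1$ the two slopes $V_1,V_2$ are positive. There, $I(x)=\int V_1V_2\,dy$ satisfies
\[
2I'=\int\big(V_1^2\partial_yV_2+V_2^2\partial_yV_1\big)dy,\qquad I(1)=\tfrac12|b_2|\ell\,V_1(1,Y)\ge ce^{-Y^2/4\lambda}.
\]
In this strip $\sigma[\Theta]=\lambda\partial_y(V_1-V_2)+V_1V_2$. The inner integral in \eqref{e:I} is therefore
\[
\int\big(\lambda V_2^2\partial_yV_1-\lambda V_1^2\partial_yV_2+V_1^2V_2^2\big)dy=-2\lambda I'+\int V_2^2\big(2\lambda\partial_yV_1+V_1^2\big)dy .
\]
Each $V_i$ changes sign across $x=x_i$. By \eqref{e:bps}, the two outer half-planes thus contribute $\iint g[\Theta]^2-2\lambda I(0)-2\lambda I(1)$. In total,
\begin{equation}\label{e:attr}
\cI(\Theta)=-4\lambda I(1)+\int_0^1\!\!\int V_2^2\big(2\lambda\partial_yV_1+V_1^2\big)+\iint_{x\notin[0,1]}g[\Theta]^2 .
\end{equation}
From \eqref{e:Psib}, $2\lambda\partial_yV_1+V_1^2=V_1(2V_1-y/x)$ and $V_1\le C_1x^{-1/2}$. This factor is integrable on the strip and nonpositive for $y\ge2C_1$. So the middle term is at most $Ce^{-(Y-2C_1)^2/2\lambda}$. Fix $Y$ so large that the first two terms have a negative sum.

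The last term can be made arbitrarily small. For $\varphi=0$ we have $g[\Theta]=V_1V_2\in L^2$ outside the strip. For $x>1+\tau$, replace $\Theta$ by the bounded solution of $g=0$ with the same trace at $x=1+\tau$, and do likewise for $x<-\tau$. The remaining integral tends to zero with $\tau$. Cut off the correction as in Lemma \ref{l:id}(ii), and mollify it.
\end{proof}

\section{Coercivity and rigidity of stripes}\label{s:3}

The density $\cF$ oscillates even on stripes, so it does not measure their distortion locally. We correct it by null Lagrangians. This follows the spirit of the Jin--Kohn bound for folds \cite{JK} and of the one-dimensional theory in \cite{LM}.

\subsection{A nonnegative energy density}

\begin{lemma}\label{l:U}
Let $a_0=2/\sqrt3$. For small $\mu>0$ there is a periodic equilibrium
\[
U=\sqrt\mu\,\Big((a_0+O(\mu))\cos kx-\mu\frac{a_0^3}{256}\cos3kx+O(\mu^2)\Big),\qquad k=1+O(\mu^2),
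\]
which is even, odd about $\ell/4$, and satisfies $\langle U''^2\rangle=\langle U'^2\rangle$. As a function of $(\mu,kx)$, the quotient $U/\sqrt\mu$ is smooth up to $\mu=0$. With $e_*=\langle\cF(U)\rangle=-\mu^2/6+O(\mu^3)$,
\begin{equation}\label{e:ham}
U'U'''-\tfrac12U''^2+U'^2+P(U)=e_* .
\end{equation}
\end{lemma}

\begin{proof}
Put $\xi=kx$, $k^2=1+\mu\nu$ and $U/\sqrt\mu=\mathsf U=a\cos\xi+\mu f$, with $f$ in the $H^4$-span of $\cos3\xi,\cos5\xi,\dots$. Let $\mathsf P$ project onto these modes. The conditions become
\[
(1+k^2\partial_\xi^2)^2f=\mathsf P(\mathsf U-\mathsf U^3),\qquad \mu\nu^2a=a-2\langle\mathsf U^3\cos\xi\rangle,\qquad \tfrac12\nu a^2+\mu\langle k^2f''^2-f'^2\rangle=0 .
\]
The implicit function theorem applies at $\mu=\nu=0$, $a=a_0$, $f=-\frac{a_0^3}{256}\cos3\xi$. The left side of \eqref{e:ham} is a first integral, and its mean is $e_*$ by the zigzag condition.
\end{proof}

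Let $\Gamma=\{(U(x),U'(x)):x\in\R\}$.

\begin{proposition}\label{p:cal}
For small $\mu>0$ there are odd smooth functions $A,s$ on $\R$, with $\frac12\le A',s'\le2$, such that
\begin{enumerate}
\item[(i)] $A(U)s'(U')=-U''$;
\item[(ii)] $s''\ge0$ on $[0,\infty)$, and $s'''(0)>0$;
\item[(iii)] the function $\Phi(u,p)=P(u)-e_*-p^2+A'(u)\,p\,s(p)-\frac12A(u)^2s'(p)^2$ vanishes on $\Gamma$, and $\Phi\ge c\dist(\cdot,\Gamma)^2$ on $\R^2$ for some $c=c(\mu)>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Construction along $\Gamma$.} Let $G=U'''+2U'$ and $\Sigma(x)=\int_0^x(e_*-\cF(U))$. By \eqref{e:ham}, $\Sigma'=U'G-U''^2$. The function $\Sigma$ is odd about $0$ and $\ell/4$, where $UU'$ has its simple zeros. Hence $\Sigma=UU'(1+O(\mu))$ with a smooth factor. At $\ell/4$ we have $\Sigma'=U'G$, so $U'G/\Sigma-U'/U$ has no pole. This difference is $O(\mu)$ and odd about $0$ and $\ell/4$. Define $A$ and $s$ on the ranges of $U$ and $U'$ by
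\[
A(U)=U\exp\int_{\ell/4}^x\Big(\frac{U'G}\Sigma-\frac{U'}U\Big),\qquad s(U')=\frac{\Sigma}{A(U)} .
\]
The right sides have the symmetries of $\cos kx$ and $\sin kx$. Expansion in Chebyshev polynomials shows that they are odd smooth functions of $\cos kx$ and $\sin kx$, hence of $U$ and $U'$. Differentiation gives
\begin{equation}\label{e:As}
A's=G,\qquad As'=-U''\qquad\text{on }\Gamma .
\end{equation}
So $\Phi=0$ on $\Gamma$, by \eqref{e:ham}. Differentiating the second relation gives $A's'p-A^2s's''=-U'''$. Thus $\Phi_p=-2U'+G-U'''=0$ on $\Gamma$. Differentiating $\Phi=0$ along $\Gamma$ then gives $\Phi_u=0$.

\emph{Leading order.} Write $(u,p)=\sqrt\mu\,(\mathsf u,\mathsf p)$, $A=\sqrt\mu\,(\mathsf u+\mu A_\mu(\mathsf u))$ and $s=\sqrt\mu\,(\mathsf p+\mu s_\mu(\mathsf p))$. The functions $A_\mu,s_\mu$ are smooth up to $\mu=0$, and $A_\mu'(0)=0$. On the circle $\mathsf u^2+\mathsf p^2=\frac43$, equation \eqref{e:As} gives
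\[
A_0+\mathsf us_0'=\tfrac18(\mathsf u-\mathsf u^3),\qquad \mathsf pA_0'+s_0=\tfrac18(3\mathsf u^2-1)\mathsf p .
\]
A solution is $A_0=\frac5{32}\mathsf u^3$, $s_0=-\frac14\mathsf p+\frac3{32}\mathsf p^3$. It is the only odd one with $A_0'(0)=0$. Indeed, for the homogeneous system $\mathsf pA_0+\mathsf us_0$ is constant on the circle, hence zero, and then $\mathsf uA_0'=A_0$.

\emph{Extension.} Extend $A_0,s_0$ to $\R$ by $A_0''=\frac{15}{16}\mathsf u\,\chi(\mathsf u/R)$ and $s_0''=\frac9{16}\mathsf p\,\chi(\mathsf p/2)$, with $R$ large. Extend $A_\mu-A_0$ and $s_\mu-s_0$ to odd smooth functions supported in $(-2,2)$, of size $O(\mu)$ in $C^4$. For small $\mu$, this gives (ii) and the bounds on $A',s'$. With $s_1=s_0+\mathsf p/4$, we have $\mu^{-2}\Phi=\Phi_0+O(\mu)(1+\mathsf u^2+\mathsf p^2)$, where
\[
\Phi_0=\big[\tfrac14\mathsf u^4-\tfrac14\mathsf u^2+\tfrac16-\mathsf uA_0\big]+\big[\mathsf ps_1-\tfrac14\mathsf p^2\big]+\big[\mathsf p^2A_0'-\mathsf u^2s_1'\big].
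\]
For $|\mathsf u|\le R$ and $|\mathsf p|\le2$, this equals $\frac3{32}(\mathsf u^2+\mathsf p^2-\frac43)^2$. In general, the first bracket is at least $\frac3{32}(\mathsf u^2-\frac43)^2$. The second is at least $\frac18\mathsf p^2$ for $|\mathsf p|\ge2$. The third is nonnegative for $|\mathsf u|\le R$, and always at least $-C\mathsf u^2$ with $C$ independent of $R$.

For large $R$, therefore, $\Phi_0\ge c(1+\mathsf u^2+\mathsf p^2)$ outside any fixed annulus around the circle. On a thin annulus, $\mu^{-2}\Phi\to\Phi_0$ in $C^2$. There $\Phi$ is uniformly convex along rays, and it vanishes on $\Gamma$ with its gradient. This proves (iii).
\end{proof}

From now on $\mu$ is fixed, and constants may depend on it. Let $H(p)=1-s(p)/(ps'(p))$. This function is smooth and even, $0\le H<1$, and $H\ge cp^2$ on bounded sets by (ii). For $u\in H^2_{\rm loc}$ put $p=|\nabla u|$, $n=\nabla u/p$, $t=n^\perp$, and
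\begin{equation}\label{e:E}
\cE=\cF(u)-e_*+\operatorname{div}\big(A(u)s(p)n\big)-H(p)\det\nabla^2u,\qquad E(u;\Omega)=\int_\Omega\cE,\qquad E(u)=E(u;\R^2).
\end{equation}
The density $\cE$ is a smooth, isotropic function of the jet $Ju=(u,\nabla u,\nabla^2u)$. Let $u_{nn},u_{nt},u_{tt}$ be the entries of $\nabla^2u$ in the frame $n,t$. The divergence in \eqref{e:E} equals $A'ps+As'(\Delta u-Hu_{tt})$. Completing the square gives
\begin{equation}\label{e:sos}
\cE=\tfrac12\big(\Delta u-Hu_{tt}+As'\big)^2+\tfrac12H(2-H)u_{tt}^2+Hu_{nt}^2+\Phi(u,p).
\end{equation}

We record four consequences.
\begin{enumerate}
\item[(E1)] If $f\in H^2$ has compact support, then $\int(\cE(u+f)-\cE(u))=\int(\cF(u+f)-\cF(u))$. Indeed, $H\det\nabla^2u$ is the pullback by $\nabla u$ of an exact two-form. This proves the claim for smooth functions, and it extends by mollification.
\item[(E2)] We have $\cE\ge c(u^2+p^2+(\Delta u)^2)-C$, and $\cE$ is convex in $\nabla^2u$. So $E$ controls interior $H^2$-norms and is weakly lower semicontinuous on $H^2_{\rm loc}$.
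\item[(E3)] Since $\cE$ is smooth and nonnegative, $\sqrt\cE$ is locally Lipschitz in $Ju$. It vanishes on stripes.
\item[(E4)] Write $U'^2=F(U)$ with $F\in C^\infty(\R)$. On bounded sets of $(u,\nabla u)$ we have $\cE\ge c\sum|R_i|^2$, where
\[
R_1=|\nabla u|^2-F(u),\qquad R_2=\Delta u-\tfrac12F'(u),\qquad R_3=(u_{yy}u_x-u_{xy}u_y,\ u_{xx}u_y-u_{xy}u_x).
\]
This holds because $p^2-F$ and $As'+\frac12F'$ vanish on $\Gamma$, and $|R_3|^2=p^2(u_{tt}^2+u_{nt}^2)$.
\end{enumerate}

For a minimizing defect, (E3) and elliptic estimates give $\cE\le Cd_u^2$, so $E(u)<\infty$. By (E1), $E(u+f)\ge E(u)$ for compactly supported $f\in H^2$. By (E3) and a cutoff, this also holds whenever $Jf\in L^2\cap L^\infty$.

\subsection{Local rigidity and the Burgers number}

\begin{lemma}\label{l:zero}
If $\cE=0$ on a disc, then $u$ is a stripe there. Consequently, $d_u(z)\to0$ as $E(u;B_2(z))\to0$, uniformly in $u$.
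\end{lemma}

\begin{proof}
Since $\Phi=0$, both $u$ and $\nabla u$ are bounded. Hence all $R_i$ vanish and $u$ is smooth. It is not constant, because $F'\ne0$ at the extrema of $U$. Where $\nabla u\neq0$, the equation $R_3=0$ makes $n$ locally constant. Then $R_1=0$ shows that $u$ is a stripe on an open set. Unique continuation for $R_2=0$ extends this to the disc. The second statement follows from (E2) by compactness.
\end{proof}

The map $(n,\tau)\mapsto U(n\cdot z+\tau)$ immerses the torus $S^1\times\R/\ell\Z$ in $L^2(B_1)$ and identifies only $(n,\tau)$ with $(-n,-\tau)$. Its image $\cK$ is a Klein bottle, as is familiar for smectics \cite{CAK}. Let $\Pi$ be the smooth nearest-point projection onto $\cK$. By Lemma \ref{l:zero}, there is $\eps_0>0$ such that $\Pi_u(z)=\Pi(u(z+\cdot))$ is defined and continuous wherever $E(u;B_2(z))\le\eps_0$. We say that $u$ has \emph{Burgers number} $|b|$ on a circle if $\Pi_u$ lifts there to a closed loop $(n,\tau)$ with $\deg n=0$ and $\deg\tau=\pm b$.

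\begin{lemma}\label{l:phase}
Let $u$ be a stationary solution with $E(u)<\infty$, and let $e(z)=E(u;B_3(z))$. Then $u$ is bounded with all derivatives, and $d_u\in L^2$. Outside a disc there is a smooth phase $\phi$ such that, with $w=u-U(\phi)$,
\begin{equation}\label{e:phase}
\big||\nabla\phi|-1\big|+|\nabla^2\phi|+|Jw|\le C\sqrt e .
\end{equation}
On all large circles, $u$ has Burgers number $|\deg\phi|$.
\end{lemma}

\begin{proof}
Boundedness follows from (E2) and elliptic regularity. For large $|z|$, subtract from $u$ the nearest stripe in $L^2(B_3(z))$, and choose coordinates in which this stripe is $U(x)$. The difference $f$ is orthogonal to $U'$ and $yU'$. By Lemma \ref{l:zero} and compactness, $f\to0$ in $C^2(\overline{B_3(z)})$ as $|z|\to\infty$. So, up to errors $o(|f|+|\nabla f|)$, the residuals $R_i$ equal
\[
R_1'=2(U'f_x-U''f),\qquad R_2'=\Delta f-\tfrac12F''(U)f,\qquad R_3'=(U'f_{yy},\ U''f_y-U'f_{xy}).
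\]
Let $N$ be the sum of their $L^2$-norms on $B_3(z)$. We claim that $\|f\|_{H^1}\le CN$.

Since $\operatorname{div}R_3'=2U''f_{yy}$ and $U'^2+U''^2>0$, we have $\|f_{yy}\|_{H^{-1}}\le CN$. Using $R_2'$, we get $\|f_{xx}\|_{H^{-1}}\le C(N+\|f\|_{L^2})$. Ne\v cas's inequality \cite{AG} states that $\|h\|_{H^m}\le C(\|\nabla h\|_{H^{m-1}}+\|h\|_{H^{m-1}})$ on a disc, for all $m\in\Z$. Applied to $f_{xy}$ with $m=-1$, and then to $\nabla f$ with $m=0$, it gives $\|f\|_{H^1}\le C(N+\|f\|_{L^2})$. If $N=0$, then $f$ is smooth, $f=c(y)U'$, and $c''=0$. Orthogonality and Rellich's theorem therefore remove the term $\|f\|_{L^2}$, uniformly in the position of the disc. This proves the claim.

Absorbing the errors and using (E4), we get $\|f\|_{H^1}\le C\sqrt{e(z)}$. In particular $d_u\in L^2$. As $f$ is a difference of two solutions, the same bound holds in each $C^m(B_2(z))$. Let $(n,\phi)$ be a local lift of $\Pi_u$. For a stripe, $n$ is constant and $\nabla\phi=n$. Smoothness of $\Pi$ thus gives \eqref{e:phase} and $|\nabla n|\le C\sqrt e$.

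Since $e\in L^1$, there are circles with radii tending to infinity on which $\oint|\nabla n|\to0$. On these circles the lift closes up and $\deg n=0$. Hence the lift is single-valued outside a disc.
\end{proof}

\subsection{The wave vector at infinity}

The bound $\nabla^2\phi\in L^2$ alone would allow the stripes to keep rotating as $|z|\to\infty$. We exclude this by following their normals.

\begin{lemma}\label{l:dir}
In Lemma \ref{l:phase}, $\nabla\phi$ has a limit at infinity. Rotate so that the limit is $e_1=(1,0)$. Then $\psi=\phi-x$ is admissible, and $\|v(x,\cdot)\|\to0$ as $|x|\to\infty$.
\end{lemma}

\begin{proof}
Let $\eta_r$ be a radial mollifier supported in $B_r$. Put $m=\nabla\phi$ and $m_r=\eta_r*m$. For large $|z|$, solve
\[
\dot\gamma=\pm m_{r(t)}(\gamma),\qquad \gamma(0)=z,\qquad r(t)=\sqrt{1+t},
\]
with the sign chosen so that $\pm m(z)\cdot z\ge0$. Let $e_t=\int_{B_{r(t)}(\gamma(t))}e$. Since $m_r$ is a gradient, $(m_r\cdot\nabla)m_r=\frac12\nabla|m_r|^2$. For every constant vector $c$,
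\[
|m_r|^2=1+\eta_r*(|m|^2-1)-\eta_r*|m-c|^2+|m_r-c|^2 .
\]
Together with \eqref{e:phase}, Poincar\'e's inequality and $|\partial_rm_r|\le C\sqrt{e_t}/r$, this gives
\begin{equation}\label{e:acc}
|\ddot\gamma|\le C\big(e_t/r+\sqrt{e_t}/r^2\big).
\end{equation}

As long as $|\dot\gamma\mp m(z)|\le\frac1{10}$, we have $|\gamma(t)|\ge\frac12(|z|+t)$ and $|\gamma(t)-\gamma(t')|\ge\frac12|t-t'|$. If the discs at times $t$ and $t'$ meet, then $|r(t)-r(t')|\le2$. Since $dt/r=2\,dr$, Fubini's theorem gives $\int e_t\,dt/r\le4\int_{|z'|>|z|/4}e$. Also $\int_0^\infty r^{-3}dt=2$. So \eqref{e:acc} and a continuity argument show that
\[
\sup_{t\ge0}|m_{r(t)}(\gamma(t))-m(z)|\le\delta(z),\qquad \delta(z)\to0\text{ as }|z|\to\infty .
\]

Let $\bar m_R$ be the mean of $m$ over $R/4<|z'|<3R$. For large $R$, the mean of $m_{r(t)}(\gamma(t))$ over $R<t<2R$ is an average of means of $m$ along the curves $\gamma(t)+r(t)z''$, $|z''|<1$. These are uniformly Lipschitz graphs in the annulus. By the trace and Poincar\'e inequalities, each such mean differs from $\bar m_R$ by at most $C\|\nabla m\|_{L^2(|z'|>R/4)}$. Thus $\limsup_R|\bar m_R-m(z)|\le\delta(z)$, and $m$ has a limit.

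Now let the limit be $e_1$, and put $\sigma_0=\phi_x-\sqrt{1-v^2}=O(\sqrt e)$. Extend $v$ and $\sigma_0$ smoothly into a large disc, with $|v|\le\frac12$. Then $v_x=\partial_y(\sqrt{1-v^2}+\sigma_0)+f$ with $f\in C_0^\infty$. Multiply by the compactly supported function $\sgn(v)(|v|-\delta)_+$, integrate over a half-plane, and let $\delta\to0$. For either sign,
\[
\tfrac12\|v(x_0,\cdot)\|^2\le\iint_{\pm(x-x_0)>0}\big(|v_y\sigma_0|+|f|\big).
\]
This proves the claims on $v$. Finally $\sigma=\sigma_0+O(v^4)\in L^2$, by \eqref{e:gn}.
\end{proof}

\section{Phase modulation and farfield asymptotics}\label{s:4}

We show that the phase of a minimizing defect almost minimizes the smectic energy, with a relative error that is a power of the energy in the farfield. An iteration over scales then determines the phase.

\subsection{Compression and bending moduli}

Let $q_\xi\ge0$ be the quadratic Taylor polynomial of $\cE$ at the jet of $U(x)$ at $x=\xi$. We use the same symbol for its bilinear form. Given $\phi=x+\psi$, put
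\[
\Lambda[\sigma,\kappa,w]=Jw+\left(0,\ U'\sigma e_1,\ \begin{pmatrix}2U''\sigma+U'\sigma_x&U'\sigma_y\\U'\sigma_y&U'\kappa\end{pmatrix}\right),
\]
with $U',U''$ evaluated at $\phi$. Suppose that at some point $|\sigma|+|v|^3+|\nabla^2\psi|+|Jw|\le\rho$ and $|v|+\rho\le\delta\ll1$. Then
\begin{equation}\label{e:taylor}
\cE(U(\phi)+w)=q_\phi(\Lambda[\sigma,\kappa,w])+O(\delta\rho^2).
\end{equation}
Indeed, $|\nabla\phi|^2=1+2\sigma+\psi_x^2$ with $\psi_x^2=O(\delta\rho)$, and $\nabla\psi_x=\nabla\sigma+O(\delta\rho)$. So the jet of $U(\phi)+w$ differs by $\Lambda+O(\delta\rho)$ from that of the stripe with phase $\phi$ and normal $\nabla\phi/|\nabla\phi|=e_1+O(\delta)$. At that jet, $\cE$ vanishes with its gradient.

\begin{lemma}\label{l:cell}
Let $\phi=x$ and let $\sigma,\kappa$ be constants. There are $c_\parallel,c_\perp>0$ such that
\[
\min\big\{\langle q_x(\Lambda[\sigma,\kappa,w])\rangle:\ w=w(x)\ \ell\text{-periodic}\big\}=c_\parallel\sigma^2+c_\perp\kappa^2 .
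\]
The minimum is attained at $w=\sigma w_1+\kappa w_2$, with $w_1,w_2$ smooth.
\end{lemma}

\begin{proof}
By \eqref{e:E}, $\langle q_x(Jw)\rangle=\frac12\langle w\mathcal Lw\rangle$, where $\mathcal L=(\partial_x^2+1)^2-\mu+3U^2$. The functional is bounded below, so its linear part annihilates $\ker\mathcal L$. The Fredholm alternative gives $w_1,w_2$. The reflection $x\mapsto-x$ shows that the minimum is even in $\kappa$, so there is no cross term.

If the minimum vanishes, then the linearizations of $R_3$ and $R_1$ vanish, by (E4). This means $U'^2\kappa=0$ and $U'^2\sigma+U'w'-U''w=0$. Hence $\kappa=0$ and $w=(c-\sigma x)U'$, and periodicity forces $\sigma=0$.
\end{proof}

We define $\lambda=\sqrt{c_\perp/c_\parallel}$.

\begin{remark}\label{r:lambda}
Expanding the mean energy of $(U+\sigma w)((1+\sigma)x)$ in $\sigma$, and the second variation in the direction $(U'-\nu^2w)\cos\nu y$ in $\nu$, one finds
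\[
c_\parallel=2\langle U'^2\rangle-8\langle f'\mathcal L^{-1}f'\rangle,\qquad c_\perp=\tfrac12\langle U'^2\rangle-2\langle f\mathcal L^{-1}f\rangle,\qquad f=U'''+U' .
\]
In particular $\lambda\to\frac12$ as $\mu\to0$. These formulas are not used in the proofs.
\end{remark}

From now on we divide $\cE$, $E$ and $q$ by $c_\parallel$. Let $\Lambda_1=\Lambda[1,0,w_1]$ and $\Lambda_2=\Lambda[0,1,w_2]$ be the periodic jets from Lemma \ref{l:cell}. Then
\begin{equation}\label{e:cell}
\langle q(\sigma\Lambda_1+\kappa\Lambda_2)\rangle=\sigma^2+\lambda^2\kappa^2,\qquad \langle q(\Lambda_i,Jw)\rangle=0\quad\text{for all periodic }w(x).
\end{equation}
Our modulation ansatz is
\[
\cU[\psi]=U(\phi)+\sigma w_1(\phi)+\kappa w_2(\phi),\qquad\phi=x+\psi .
\]

\subsection{Comparison of the two energies}

For the rest of this section, $u$ is a minimizing defect, $\psi$ is its phase from Lemma \ref{l:dir}, and $\psi_r=\eta_r*\psi$ is computed with local branches. Constants may depend on $u$.

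\begin{proposition}\label{p:comp}
Let $Q=Q(L,W)$ with $W\le L$, and let $\Omega=(\frac12Q)^c$. Suppose that $E(u;(\frac14Q)^c)\le T$ and $(T+1/W)^{1/40}\le\eps$, where $\eps$ is sufficiently small. Put $r=\eps^{-2}$.
\begin{enumerate}
\item[(i)] Outside $\frac13Q$ we have $|\psi_r-\psi|\le C\eps$, and
\[
E(u;\Omega)-C\eps T\le S(\psi_r;(\tfrac13Q)^c)\le CT .
\]
\end{enumerate}
Let $\tilde\psi=\psi_r+\varphi$ be admissible, with $\varphi$ real-valued and zero on $\frac12Q$, and $\sup_x\|\tilde v\|\le C_1$. The following hold, with constants that also depend on $C_1$.
\begin{enumerate}
\item[(ii)] If $\cD(\tilde\psi;\Omega)\le\cD(\psi_r;\Omega)+T$, there is a smooth $\tilde u$, equal to $\cU[\eta_r*\tilde\psi]$ on $\Omega$, with
\[
E(\tilde u)\le E(u)+\cD(\tilde\psi;\Omega)-\cD(\psi_r;\Omega)+C\eps T .
\]
\item[(iii)] If $\varphi$ is bounded, then $\cD(\psi_r;\Omega)\le\cD(\tilde\psi;\Omega)+C\eps T$.
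\end{enumerate}
\end{proposition}

\begin{proof}
Note that $r^8(\sqrt T+1/W)\le\eps$. Let $\rho^2=e+v^6$, and let $[f](z)$ be the mean of $f$ over the square of side $2r$ centered at $z$. By \eqref{e:gn} and \eqref{e:phase}, $\int\rho^2\le CT$ outside $0.28\,Q$. Outside $0.3\,Q$, Lemma \ref{l:dir} and \eqref{e:phase} give
\[
|v|\le[v^2]^{1/2}+Cr\sqrt T\le C\eps,\qquad |\psi_r-\psi|\le Cr^2\sqrt T .
\]
So \eqref{e:taylor} applies there, with $C\rho$ in place of $\rho$ and $\delta=C\eps$. Choose $t\in(0.35,0.45)$ such that the $10r$-neighborhood $\mathcal O$ of $\partial(tQ)$ satisfies
\begin{equation}\label{e:layer}
\int_{\mathcal O}\rho^2\le CrT/W .
\end{equation}
Put $\Omega_t=(tQ)^c$.

\emph{Lower bound.} Write $\equiv$ for equality up to terms $\operatorname{div}O(\rho)+O(\eps\rho)$. If $f$ is periodic and $a=O(\rho)$, then $f(\phi)a_x\equiv-f'(\phi)a$ and $f(\phi)a_y\equiv0$. Applying these rules to $\Lambda=\Lambda[\sigma,\kappa,w]$ gives
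\[
q_\phi(\Lambda_i(\phi),\Lambda)\equiv k_{i0}(\phi)w+k_{i1}(\phi)\sigma+k_{i2}(\phi)\kappa ,
\]
with periodic coefficients $k_{ij}$. The second identity in \eqref{e:cell} says that $k_{i0}=0$. It also shows that $\langle k_{ij}\rangle=\langle q(\Lambda_i,\Lambda_j)\rangle$ for $j=1,2$.

For periodic $f(x)$ we have $J(fU')=fJU'+\Lambda[f',0,0]$, and $JU'$ lies in the kernel of $q$. Testing \eqref{e:cell} with $fU'$ gives $\langle k_{i1}f'\rangle=0$, so $k_{i1}$ is constant. The oscillating part of $k_{i2}$ drops out, because $f'(\phi)\kappa\equiv-f(\phi)\partial_y\psi_{xy}\equiv0$. Thus
\[
q_\phi(\Lambda_1,\Lambda)\equiv\sigma,\qquad q_\phi(\Lambda_2,\Lambda)\equiv\lambda^2\kappa .
\]

Fix $z$. Let $a_1=\eta_r*\sigma(z)$, $a_2=\eta_r*\kappa(z)$ and $\Lambda_0=a_1\Lambda_1(\phi)+a_2\Lambda_2(\phi)$. Convolve the inequality $q(\Lambda)\ge2q(\Lambda_0,\Lambda)-q(\Lambda_0)$ with $\eta_r$. Since $\eta_r*f(\phi)=\langle f\rangle+O(\eps)$ for periodic $f$, we obtain $a_1^2+\lambda^2a_2^2\le\eta_r*\cE+C\eps[\rho^2]$ at $z$. Moreover $\kappa[\psi_r]=a_2$, and $|\sigma[\psi_r]-a_1|\le Cr^2[e]$ by Poincar\'e's inequality. Hence
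\begin{equation}\label{e:lowpt}
\cS[\psi_r]\le\eta_r*\cE+C\eps[\rho^2]\qquad\text{outside }\tfrac13Q .
\end{equation}
This gives the upper bound in (i). With \eqref{e:layer}, it also gives
\begin{equation}\label{e:low}
S(\psi_r;\Omega_t)\le E(u;\Omega_t)+C\eps T .
\end{equation}

\emph{Upper bound.} Let $\tilde\psi$ be as in (ii). By Lemma \ref{l:id}, $S(\tilde\psi;(\frac13Q)^c)\le CT$. Put $\hat\psi=\eta_r*\tilde\psi$ and $\tilde\rho^2=[\tilde\cS]$. Outside $0.34\,Q$ we have $\tilde\rho\le C\sqrt T/r$ and $|\hat v|\le C[\tilde v^2]^{1/2}\le C\eps$.

On a square of side $2r$, let $\bar v(x)$ be the average of $\tilde v(x,\cdot)$ against a smooth bump of width $r$. From $\tilde v_x=\tilde\sigma_y-\tilde v\tilde\kappa$ we get $\int|\bar v'|\,dx\le Cr\tilde\rho$. With Poincar\'e's inequality in $y$, this yields a constant $c$ such that $[(\tilde v-c)^2]\le Cr^2\tilde\rho^2\le C\eps\tilde\rho$. Now
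\[
\hat\sigma=\eta_r*\tilde\sigma-\tfrac12\eta_r*(\tilde v-c)^2+\tfrac12\big(\eta_r*(\tilde v-c)\big)^2,\qquad\hat\kappa=\eta_r*\tilde\kappa .
\]
It follows that $|\nabla^j\hat\sigma|+|\nabla^j\hat\kappa|\le Cr^{-j}\tilde\rho$ for $j\le2$, that $|\nabla^2\hat\psi|\le C\tilde\rho$, and that $\hat\cS\le\eta_r*\tilde\cS+C\eps\tilde\rho^2$. For $\hat u=\cU[\hat\psi]$, expansion \eqref{e:taylor} gives
\[
\cE(\hat u)=q_{\hat\phi}(\hat\sigma\Lambda_1+\hat\kappa\Lambda_2)+O\big(\eps(\tilde\rho^2+\hat v^6)\big)=\hat\cS+\partial_xO(\tilde\rho^2)+O\big(\eps(\tilde\rho^2+\hat v^6)\big).
\]
In the second step we used \eqref{e:cell} and wrote the oscillating coefficients as derivatives. Integrate over $\Omega_t$. We bound $\int\hat v^6$ by \eqref{e:gn}. On $\mathcal O$ we have $\tilde\psi=\psi_r$, so \eqref{e:layer} and \eqref{e:lowpt} control the boundary terms. The result is
\begin{equation}\label{e:up}
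E(\hat u;\Omega_t)\le S(\tilde\psi;\Omega_t)+C\eps T .
\end{equation}

\emph{Gluing.} Wherever $\hat\psi=\eta_r*\psi_r$, estimate \eqref{e:phase} gives
\begin{equation}\label{e:diff}
|J(\hat u-u)(z)|^2\le Cr^4\int_{B_{5r}(z)}\rho^2 .
\end{equation}
Let $\tilde u$ interpolate from $u$ to $\hat u$ in a layer of unit width just inside $\partial(tQ)$. By (E3), \eqref{e:layer} and \eqref{e:diff}, this layer carries energy at most $Cr^6T/W\le C\eps T$. Thus
\begin{equation}\label{e:glued}
E(\tilde u)\le E(u)-E(u;\Omega_t)+S(\tilde\psi;\Omega_t)+C\eps T .
\end{equation}
Now \eqref{e:low} and Lemma \ref{l:id}(i) prove (ii).

If $\varphi$ has compact support, then $J(\tilde u-u)\in L^2\cap L^\infty$ by \eqref{e:diff}, so $E(\tilde u)\ge E(u)$. With $\varphi=0$ in \eqref{e:glued}, this completes (i). For (iii) we may assume $\cD(\tilde\psi;\Omega)\le\cD(\psi_r;\Omega)$. Apply (ii) to $\psi_r+\chi_R\varphi$ and let $R\to\infty$, using Lemma \ref{l:id}(ii).
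\end{proof}

\subsection{Convergence to a self-similar profile}

Let $\cP_L=Q(L,\sqrt L)$.

\begin{proposition}\label{p:far}
After a translation of $u$, there is a profile $\Psi$ of the form \eqref{e:prof} such that $\psi-\Psi\to0$ at infinity. For large $L$ there are $r=o(\sqrt L)$ and a smooth function $u_L$ with
\[
u_L=\cU[\eta_r*\Psi]\quad\text{outside }3\cP_L,\qquad E(u_L)\le E(u)+o(L^{-1/2}).
\]
\end{proposition}

\begin{proof}
\emph{Step 1: iteration over scales.} Let $\gamma=1/1200$ and $M=10^4$. We will choose constants $C_0$, $K$, $L_0$, in this order. Put
\[
L_j=M^jL_0,\qquad W_j=M^{(1+\gamma)j/2}L_0,\qquad h_j=M^{\gamma j}L_0/K,\qquad Q_j=Q(L_j,W_j),
\]
so that $W_j^2=Kh_jL_j$. Put also
\[
T_j=E(u;(\tfrac14Q_j)^c)+L_j^{-1/2},\qquad \eps_j=(T_j+1/W_j)^{1/40},\qquad r_j=\eps_j^{-2},\qquad D_j=\cD(\psi_{r_j};Q_j^c).
\]
Then $\sup_j\eps_j\to0$ as $L_0\to\infty$. Let $N_j$ be the supremum of $|\psi|$ over $Q_j$, outside a fixed box containing the core. We claim that
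\begin{equation}\label{e:ind}
N_j\le h_j,\qquad T_j\le C_0h_jW_j/L_j\qquad\text{for all }j\ge0 .
\end{equation}
For $j=0$ and large $L_0$ this holds, because $\nabla\psi\to0$ gives $N_0=o(L_0)$.

Assume \eqref{e:ind} for $j$. Then $T_j\sqrt{L_j}\le C_0K^{1/2}h_j^{3/2}$. Apply Lemma \ref{l:trunc} to $\psi_{r_j}$ and $Q_j$, with $T=CT_j$. The exponent in $\omega$ is at most $(C+CC_0^{2/3}K^{1/3}-cK)h_j$, which is below $-h_j$ for large $K$. Since $h_j\ge L_j^\gamma/K$, we get $\omega\le1/L_j\le\eps_jT_j$ for large $L_0$. Use Proposition \ref{p:comp}(iii) and let $Q^*$ exhaust the plane. This gives
\begin{equation}\label{e:Dj}
D_j\le C\eps_jT_j .
\end{equation}

Next apply \eqref{e:fk2} to $\psi_{r_j}$ in $\{x>0\}\setminus Q_j$, at points of $Q_{j+1}$. On the boundary of this region, $|\psi_{r_j}|\le N_j+C\eps_j+C\sqrt{D_j|y|}$. A standard normal variable $X$ satisfies $\log\mathbb E\exp\sqrt{a|X|}\le C(a^{1/2}+a^{2/3})$. With the Cauchy--Schwarz inequality, Lemma \ref{l:kh} and $W_j\ge\sqrt{L_j}$, we obtain
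\begin{equation}\label{e:Nj}
N_{j+1}\le N_j+C\big(\eps_j+(D_jW_j)^{1/2}+(D_j\sqrt{L_j})^{2/3}\big).
\end{equation}
By \eqref{e:ind} and \eqref{e:Dj}, the right side is at most $(1+C'\sqrt{\eps_j})h_j$, with $C'$ independent of $j$ and $L_0$. So $N_{j+1}\le h_{j+1}$ for large $L_0$.

Finally, apply Proposition \ref{p:comp}(i) to the box $\frac12Q_{j+1}$, keeping $T_j$ and $\eps_j$. Then apply Lemma \ref{l:cacc} to $\frac1{12}Q_{j+1}\supset Q_j$. We find
\[
T_{j+1}\le C\eps_jT_j+C_2h_{j+1}W_{j+1}/L_{j+1},
\]
with $C_2$ depending only on $\lambda$. Take $C_0=C_2+1$. For large $L_0$ the induction closes.

\emph{Step 2: the limit.} By \eqref{e:ind}, $T_j\le CL_j^{-1/2+3\gamma/2}$. Hence $\eps_j\le CL_j^{-10\gamma}$ and
\[
D_j+\eps_jT_j\le CL_j^{-1/2-8\gamma}.
\]
So the increments in \eqref{e:Nj} are summable, and $\psi$ is bounded. The oscillation of $\psi(0,\cdot)$ over $W_j\le\pm y\le W_{j+1}$ is at most $C(\eps_j+\sqrt{D_jW_j})$, which is also summable. Thus $\psi(0,y)$ tends to a limit $c$ as $y\to-\infty$, and the two branches tend to limits $c+\beta_\pm$ as $y\to\infty$. Let $\Psi$ be the profile with these $\beta_\pm$.

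Given a large $L$, choose $j$ with $L_j\le L^{1-2\gamma}<L_{j+1}$, and put $r=r_j$. Then
\begin{equation}\label{e:sub}
L_j=o(L),\qquad r\le W_j=o(\sqrt L),\qquad D_j+\eps_jT_j=o(L^{-1/2}).
\end{equation}
Apply \eqref{e:fk} to $\psi_r$ in $\{x>0\}\setminus Q_j$, at $z\in\partial\cP_L$. By Lemma \ref{l:kh}, the exponential factor tends to $1$ in mean. In the variables $(x/L,y/\sqrt L)$ the box $Q_j$ shrinks to the origin, so the path hits it with probability $o(1)$, uniformly in $z$. Hence $Z(z)$ is within $o(1)$ of the solution of $Z_x=\lambda Z_{yy}$ with step data $e^{-c/2\lambda}$ and $e^{-(c+\beta_+)/2\lambda}$. This shows $\psi-c-\Psi\to0$. A translation in $x$ removes $c$.

\emph{Step 3: replacing the farfield.} By Lemma \ref{l:cacc} with constant $h$, and by \eqref{e:sub}, $S(\psi_r;\cP_L^c)\le CL^{-1/2}$. Put $f=\psi_r-\Psi$ and $\tilde\psi=\Psi+\chi_{\sqrt L}f$. In the variables $(x/L,y/\sqrt L)$, on $2\cP_1\setminus\cP_1$, the function $f$ tends to zero uniformly and $f_{yy}$ is bounded in $L^2$. So $f_y\to0$ in $L^4$ there, by \eqref{e:gn}. Since $\cD(\Psi;\cP_L^c)=0$, formula \eqref{e:cut} and \eqref{e:sub} give $\cD(\tilde\psi;\cP_L^c)=o(L^{-1/2})$. On $\cP_L$ we have $\tilde\psi=\psi_r$. Proposition \ref{p:comp}(ii), for the box $Q_j$, now yields $u_L$.
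\end{proof}

\section{Gluing and concentration-compactness}\label{s:5}

We minimize $E$ at Burgers number one. As in other problems with a topological charge \cite{Li,Es}, a minimizing sequence might split into pieces, for example with charges $3$ and $-2$. We exclude this by transferring Lemma \ref{l:int} to the Swift--Hohenberg energy. Minimizing defects are always normalized as in Proposition \ref{p:far}.

\subsection{Minimal energies}

Let $\vartheta=\frac\ell2\sgn(x)\,\Xi(y/\sqrt{|x|})$, where $\Xi$ is smooth, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$. This is a smooth phase of degree one on $\R^2\setminus\{0\}$. Let $\cA_b$ be the set of $u\in H^2_{\rm loc}(\R^2)$ that have the form
\[
u=U(x+\psi)+w,\qquad\psi=b\vartheta+f,
\]
outside a compact set. Here $f$ and $w$ are smooth and real, $f$ is bounded, and $f_x,f_y^2,\nabla^2f,Jw$ belong to $L^2$ and tend to zero at infinity. Near infinity, \eqref{e:taylor} gives
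\begin{equation}\label{e:crude}
\cE(u)\le C\big(\psi_x^2+\psi_y^4+|\nabla^2\psi|^2+|Jw|^2\big).
\end{equation}
For $\psi=b\vartheta$ and $w=0$, this is $O(x^{-2})$ on $y^2\le|x|$ and zero elsewhere, hence integrable. So $E_b=\inf_{\cA_b}E$ is finite. Members of $\cA_b$ have Burgers number $|b|$ on large circles.

\begin{lemma}\label{l:Eb}
A minimizing defect whose profile has degree $b$ satisfies $E(u)=E_b$. Moreover, $E_{b+b'}\le E_b+E_{b'}$ for all $b,b'\in\Z$.
\end{lemma}

\begin{proof}
Given $u,u'\in\cA_b$, interpolate between their pairs $(f,w)$ with $\chi_R$. The resulting function equals $u'$ on $Q(R^2,R)$ and $u$ near infinity. Its energy tends to $E(u')$, by \eqref{e:crude} and the bounds on $\chi_R$ following \eqref{e:cut}. A minimizing defect belongs to $\cA_b$, by Proposition \ref{p:far}, Lemma \ref{l:dir}, \eqref{e:phase} and \eqref{e:gn}. So its energy is at most $E(u')$ for every $u'\in\cA_b$.

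By the same interpolation, it suffices for the second claim to combine two functions that equal $U(x+b\vartheta)$ and $U(x+b'\vartheta)$ outside a disc. Let $z_Y=(-b\ell/2,Y)$, and take $U(x+b\vartheta(z)+b'\vartheta(z-z_Y))$. For large $Y$ we can insert the two cores at $0$ and $z_Y$. The energy densities add, except where the two parabolic regions overlap. That happens only for $|x|\ge cY^2$ and contributes $O(1/Y)$.
\end{proof}

\subsection{Gluing defects along a smectic phase}

\begin{proposition}\label{p:glue}
Let $u^i$ be one or two minimizing defects, with profiles $\Psi^i$ of degree $b_i$. Let $\Theta$ be as in \eqref{e:I}. Then, as $L\to\infty$,
\[
E_{\sum b_i}\le\sum_iE(u^i)+L^{-1/2}\big(\cI(\Theta)+o(1)\big).
\]
\end{proposition}

\begin{proof}
We first modify $\Theta$ near each $z_i$. Move $z_i$ to the origin, write $\Theta=\Psi+f$, and put $c=f(0)$ and $\theta=f_y(0)$. For small $\delta$, replace
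\[
\Psi\ \text{ by }\ \Psi\big(x,y-\theta x\chi(x/\delta^2)\big),\qquad f\ \text{ by }\ f+\chi_\delta\cdot\big(c+\theta y-\tfrac12\theta^2x-f\big).
\]
This changes $\Theta$ only for $|x|\le2\delta^2$. The new $f_x,f_y,f_{yy}$ are bounded uniformly in $\delta$. In \eqref{e:cross}, the shift translates $V$ and subtracts a bounded function of $x$ from $f_y$ in the products $Vf_y$. So the inner integral remains $O(|x|^{-1/2})$, and $\cI$ changes by $O(\delta)$. We may therefore assume that near $z_i$, in centered coordinates,
\begin{equation}\label{e:gal}
\Theta=c+\theta y-\tfrac12\theta^2x+\Psi^i(x,y-\theta x).
\end{equation}
There, $\sigma[\Theta]$ and $\kappa[\Theta]$ are those of $\Psi^i$, evaluated at $(x,y-\theta x)$.

Next consider functions of the form
\begin{equation}\label{e:form}
U(\phi)+L^{-1}\big(a_1w_1(\phi)+a_2w_2(\phi)\big),\qquad\phi=x+a_0 ,
\end{equation}
where the $a_j$ depend on $L$ and are evaluated at $(x/L,y/\sqrt L)$. Suppose $(a_0,a_1,a_2)\to(\Theta,\sigma[\Theta],\kappa[\Theta])$ in $C^2$ on a compact region of the rescaled plane. By \eqref{e:taylor}, $L^2\cE=q_\phi(\sigma[\Theta]\Lambda_1+\kappa[\Theta]\Lambda_2)+o(1)$. Averaging over the fast phase, we see that the energy in this region is $L^{-1/2}(S(\Theta)+o(1))$. For $\cU[\Theta(x/L,y/\sqrt L)]$ this extends to neighborhoods of infinity, because $L^2\cE\le C(|x|+y^2)^{-2}$ in the rescaled variables. The same applies to $\cU[\eta_r*\Psi^i]$ when $r=o(\sqrt L)$.

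Take $u^i_{\tau L}$ from Proposition \ref{p:far}, with $\tau>0$ small and fixed. Rotate it by the angle $\theta/\sqrt L$ and move its center to $(X,\sqrt L\,y_i)$, where $X=Lx_i+O(1)$ and $X\equiv-c\pmod\ell$. This does not change its energy. In rescaled coordinates centered at $z_i$, the rotated coordinates converge to $(x,y-\theta x)$. The rotation and translation of the carrier $x$ add $c+\theta y-\frac12\theta^2x+o(1)$ to the phase. So on a fixed small annulus around $z_i$, the moved function has the form \eqref{e:form} with limit \eqref{e:gal}.

On this annulus, interpolate its triple $(a_0,a_1,a_2)$ with that of $\cU[\Theta(x/L,y/\sqrt L)]$, and use the latter function outside. The result belongs to $\cA_{\sum b_i}$. Let $\mathcal O_i$ be the region enclosed by the annulus, and let $\mathcal O_i'$ be its image in the coordinates $(x,y-\theta x)$. The energy is
\[
\sum_iE(u^i_{\tau L})+L^{-1/2}\Big(S\big(\Theta;(\textstyle\bigcup\mathcal O_i)^c\big)-\sum_iS\big(\Psi^i;(\mathcal O_i')^c\big)+o(1)\Big).
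\]
By \eqref{e:gal}, the omitted regions contribute equally on each vertical line. So the bracket equals $\cI(\Theta)+o(1)$. Finally, $E(u^i_{\tau L})\le E(u^i)+o(L^{-1/2})$.
\end{proof}

\subsection{Torque balance and compactness --- conclusion of the proofs}

\begin{proof}[Proof of Theorem \ref{t:2}]
By Proposition \ref{p:far} and \eqref{e:phase}, $u-U(x+\Psi)\to0$ for a profile $\Psi$ of some degree $b$. Derivatives converge by interpolation. Since $E(u)=E_b$, Proposition \ref{p:glue} gives $\cI(\Psi+\varphi)\ge0$ for all $\varphi\in C_0^\infty$. By Lemma \ref{l:int}(i), $\beta_++\beta_-=0$, so $\Psi=\Psi_b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:1}]
Let $u_j\in\cA_1$ with $E(u_j)\to E_1$. The set where $E(u_j;B_2(z))>\eps_0$ is covered by a bounded number of discs of radius $4$. Along a subsequence, we group these into discs $B_R(z_j^i)$, $1\le i\le N$, with $R$ fixed and $|z_j^i-z_j^{i'}|\to\infty$ for $i\ne i'$. By (E2), we may assume that $u_j(z_j^i+\cdot)\rightharpoonup u^i$ in $H^2_{\rm loc}$, and then
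\[
\sum_iE(u^i)\le E_1 .
\]

For $f\in C_0^\infty$ we have $E(u_j+f(\cdot-z_j^i))-E(u_j)\ge-o(1)$. By (E1), this difference can be computed with $\cF$. It is affine in the derivatives of $u_j$, so it passes to the limit. Hence $u^i$ satisfies \eqref{e:min} and is a stationary solution. By Lemma \ref{l:phase}, it is a minimizing defect.

Enlarge $R$ so that the Burgers number of $u^i$ on $\partial B_R$ is its Burgers number at infinity. By strong convergence in $L^2_{\rm loc}$, the function $u_j$ has the same Burgers number on $\partial B_R(z_j^i)$ for large $j$. Outside these discs $\Pi_{u_j}$ is continuous. It lifts to the torus on every boundary circle, and hence on the whole perforated plane. By additivity of the degree, there are integers $b_i$ with
\[
\sum_ib_i=1
\]
such that $u^i$ has Burgers number $|b_i|$. In particular $N\ge1$. By Theorem \ref{t:2}, $u^i$ has the profile $\Psi_{b_i}$ after a rigid motion and possibly a reflection. By Lemma \ref{l:Eb}, $E(u^i)=E_{b_i}$.

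Suppose that some $b_i$ is negative, say $b_1>0>b_2$. Lemma \ref{l:int}(ii) and Proposition \ref{p:glue} give $E_{b_1+b_2}<E_{b_1}+E_{b_2}$. By Lemma \ref{l:Eb},
\[
E_1\le E_{b_1+b_2}+\sum_{i\ge3}E_{b_i}<\sum_iE(u^i)\le E_1,
\]
a contradiction. So all $b_i\ge0$, and one of them equals $1$. The corresponding $u^i$ is the required solution.
\end{proof}

\section{Discussion}\label{s:6}

We obtained a dislocation as an energy minimizer at a fixed parameter value. The farfield is part of the existence proof: it decides the sign of the interaction between distant defects, and that sign prevents splitting.

Smallness of $\mu$ enters only in Lemma \ref{l:U} and Proposition \ref{p:cal}. The later arguments use an even periodic equilibrium with two nondegenerate critical points per period, together with the functions $A$ and $s$. Extending the theorems to a given larger $\mu$ thus reduces to an ordinary differential equation and an inequality in two variables. We have not estimated $\mu_0$.

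The method does not describe the core. We do not prove that the minimizer is unique or even in $x$, nor do we decide whether $E_b$ is attained for $|b|\ge2$. Disclinations lie outside our framework, since Lemma \ref{l:phase} shows that they have infinite energy.

Dynamically, we prove spectral stability only. Nonlinear stability has to contend with the degenerate phase diffusion at the zigzag boundary. For other background wavenumbers, formal theory predicts steady climb \cite{SZ,PZM}, and the solution found here is a natural starting point for constructing such traveling dislocations.

\end{document}
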